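\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\bE}{\mathbb E}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\gq}{\mathfrak q}
\newcommand{\gl}{\mathfrak l}
\newcommand{\gu}{\mathfrak u}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\vol}{\operatorname{vol}}

\title{Convexity and cohomology growth on $Sp(n,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We establish an Alexandrov--Fenchel inequality on closed quaternionic hyperbolic manifolds, and deduce that the bound conjectured by Sarnak and Xue for the second Betti numbers of congruence covers holds for all torsion free cocompact lattices in $Sp(n,1)$, $n \ge 3$, with a constant depending only on $n$ and $\epsilon$.
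\end{abstract}

\maketitle

\section{Introduction}

Let $n \ge 3$, and let $X = Sp(n,1)/(Sp(n) \times Sp(1))$ be the quaternionic hyperbolic space of real dimension $4n$. Let $Y = \Gamma \backslash X$ be any closed manifold covered by $X$, and let $V$ be its volume. Property (T) implies that $b_1(Y) = 0$, so the first Betti number that can grow with $V$ is $b_2(Y)$. It is the multiplicity in $L^2(\Gamma \backslash PSp(n,1))$ of a single nontempered representation $\pi$, for which the infimum of the exponents $p$ such that the $K$-finite matrix coefficients lie in $L^p$ is $p(\pi) = 2n+1$.

The conjecture of Sarnak and Xue \cite{SX} predicts that this multiplicity is $\ll_\epsilon V^{2/p(\pi) + \epsilon}$ as $\Gamma$ runs over the principal congruence subgroups of a fixed arithmetic lattice. We show that their bound holds with no congruence hypothesis, and uniformly over all commensurability classes.

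\begin{theorem}
\label{main}
Every closed manifold $Y$ covered by $X$ satisfies
\[
b_2(Y) \ll V^{2/(2n+1)} \log^{4n+4}(2+V),
\]
where the implied constant depends only on $n$.
\end{theorem}

The exponent is asymptotically optimal as $n \to \infty$: we check in Section \ref{prooflower} that known results give congruence towers with $b_2(Y) \gg V^{1/(n+3)}$. The analogue of Theorem \ref{main} for $b_1$ is false on $SO(n,1)$ and $SU(2,1)$, as these groups contain cocompact lattices that surject onto nonabelian free groups \cite{DM, Lu}.

Marshall \cite{M} proved the Sarnak--Xue bound for $b_1$ of congruence lattices in $U(2,1)$, with the sharp exponent $3/8$, and this has been extended to unitary groups of higher dimension \cite{MS, DG}; see also \cite{CM}. Those arguments rest on the classification of automorphic forms, and so apply only to congruence subgroups. For general lattices one has Gromov's bound $b_k(Y) \ll V$ \cite{BGS}, and improvements on it when the injectivity radius is large on most of $Y$ \cite{ABB, DS, FHR}. We do not know of an earlier published bound of the form $b_2(Y) = o(V)$ valid for all $Y$.

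Our proof is geometric. If $\omega$ is a harmonic 2-form on $Y$, then $(-1)^n \omega^{2n}$ is a nonnegative volume form. We bound its total mass from below by using the Hodge--Riemann relations, in a way reminiscent of Fujiki's relation \cite{F} on a hyperk\"ahler manifold. The main step is to show that a unit ball can carry only a proportion $O(V^{-1/(2n+1)})$ of this mass. To do this, we treat certain functions on $Y$ as support functions of convex bodies, and the square of $\omega$ as a nef class, and prove an Alexandrov--Fenchel inequality involving both (Proposition \ref{mixed}). The theorem follows because a space of forms of large dimension must contain forms that concentrate, as in the bound of \cite{BD} for Euclidean subspaces of $\ell^N_{2n}$. The same inequality shows that a positive proportion of $Y$ lies within twice the optimal distance of any given point (Corollary \ref{balls}).

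The differential operators we use come from the quaternionic complexes of Baston \cite{B}, and their multiplicative properties are part of Alesker's quaternionic pluripotential theory \cite{A1, A2}. The spectral argument in Proposition \ref{index} is modelled on the Bochner proof of the Alexandrov--Fenchel inequality by Shenfeld and van Handel \cite{SH}, which develops a method of Hilbert. Arithmeticity enters only through a weak lower bound for the injectivity radius. We do not treat higher degrees, nonuniform lattices, or the case $n = 2$.

\section{Notation}

\subsection{The manifold $Y$}

We give $X$ the metric with sectional curvatures in $[-4,-1]$, so that a ball of radius $R$ has volume $\ll e^{(4n+2)R}$. Implied constants depend only on $n$ unless we indicate otherwise. For a function $f$ on $Y$, we write $\int f$ for its integral with respect to the Riemannian \emph{probability} measure. We have $V \gg 1$ by the Kazhdan--Margulis theorem, and we set $\ell = \log(2+V)$.

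The lattice $\Gamma$ is arithmetic \cite{C, GS}. It therefore follows from the main theorem of \cite{GV} that the systole of $Y$ is $\gg (\log \log V)^{-3}$ when $V$ is large. As there are finitely many $Y$ of bounded volume, we have in all cases
\begin{equation}
\label{inj}
\operatorname{inj}(Y) \gg \ell^{-1}.
\end{equation}

\subsection{Hermitian tensors}
\label{hermitian}

Let $K = Sp(n) \times Sp(1)$, and let $E$ and $H$ be the homogeneous bundles on $X$ associated to the standard representations $\C^{2n}$ and $\C^2$ of the two factors. They carry parallel symplectic forms $\varepsilon$ and $\varepsilon_H$, and the complexified tangent bundle is $E \otimes H$ with the metric $\varepsilon \otimes \varepsilon_H$. We call a tensor \emph{invariant} if it is fixed at each point by $Sp(1)$.

A \emph{Hermitian tensor} is a smooth field $\alpha$ of real, symmetric, invariant endomorphisms of the tangent bundle. We write $1$ for the identity, and $\alpha \ge 0$ or $\alpha > 0$ if $\alpha$ is everywhere positive semidefinite or definite. At each point $\alpha$ has eigenvalues $a_1, \ldots, a_n$, each repeated four times, and we define
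\[
\det \alpha = a_1 \cdots a_n, \qquad \tau(\alpha) = (a_1 + \cdots + a_n)/n.
\]
We may view $\alpha$ as an endomorphism of $E$, and $\widehat{\alpha} = \varepsilon(\alpha \, \cdot, \cdot)$ is then a section of $\Lambda^2 E^*$ with $\widehat{\alpha}^n = (\det \alpha) \varepsilon^n$. The mixed discriminant is the symmetric multilinear form defined by
\[
\widehat{\alpha}_1 \wedge \cdots \wedge \widehat{\alpha}_n = \det(\alpha_1, \ldots, \alpha_n) \, \varepsilon^n.
\]
We write $\alpha[k]$ for $k$ copies of the argument $\alpha$, so that $\tau(\alpha) = \det(\alpha, 1[n-1])$.

We need two pointwise facts, which hold for any hyperbolic polynomial \cite{G} and may be found in this form in \cite{A1}. First, the mixed discriminant of positive semidefinite tensors is nonnegative, and hence monotone in each of them. Second, if $\beta, C_3, \ldots, C_n > 0$ then we have Alexandrov's inequality
\begin{equation}
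\label{alex}
\det(\alpha, \alpha, C_3, \ldots, C_n) \det(\beta, \beta, C_3, \ldots, C_n) \le \det(\alpha, \beta, C_3, \ldots, C_n)^2
\end{equation}
for every Hermitian $\alpha$.

\subsection{Harmonic forms}
\label{harmonic}

Each tangent space carries a 2-sphere of complex structures $I$, with K\"ahler forms $\omega_I$. Let $\Omega$ be the parallel 4-form given by the sum of $\omega_I^2$ over an orthonormal triple. The average of $\omega_I^{2m}$ over the sphere is $\Omega^m/(2m+1)$.

We recall the description of harmonic forms given by Matsushima's formula and the theorems of Vogan and Zuckerman \cite{VZ}; see \cite{SW} for a differential geometric treatment. Let $\p = E \otimes H$. A harmonic $k$-form is a sum of forms lying in the isotypic components of $\Lambda^k \p$ with highest weights $2\rho(\gu \cap \p)$, where $\gq = \gl \oplus \gu$ runs over the $\theta$-stable parabolic subalgebras. The multiplicity of this $K$-type in $\Lambda^k \p$ is $\dim H^{k-R}(\gl, L \cap K; \C)$, where $R = \dim (\gu \cap \p)$.

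The weights of $\p$ are $\pm e_i \pm e_0$, $1 \le i \le n$, and $\gq$ is determined by a vector with coordinates $x_1 \ge \cdots \ge x_n \ge 0$ and $x_0 \ge 0$. There are two cases.

\begin{itemize}
\item If $x_0 = 0$ and exactly $j$ of the $x_i$ are positive, then $R = 2j$ and the highest weight is $2e_1 + \cdots + 2e_j$. The multiplicity in $\Lambda^k \p$ is $b_{k-2j}(\bH P^{n-j})$. We let $P_j$ be the unique copy of this type in $\Lambda^{2j} \p$.
\item If $x_0 > 0$, let $a$ and $j$ be the numbers of $i \ge 1$ with $x_i \ge x_0$ and $x_i > x_0$ respectively. Then $R = 2n - a + j \ge n$, and the coefficient of $e_0$ in the highest weight is $2n - a - j$. This vanishes only if $a = j = n$, when we recover the type $P_n$.
\end{itemize}
As $n \ge 3$, it follows that every harmonic 2-form is a section of $P_1$, and in particular is invariant.

\begin{lemma}
\label{HR}
If $k \le n$ and $\eta$ is a real, closed, invariant $2k$-form on $Y$, then
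\[
(-1)^k \int_Y \eta \wedge \eta \wedge \Omega^{n-k} \ge 0.
\]
\end{lemma}

\begin{proof}
Let $\eta_j \in P_j$ be real and nonzero. It has type $(j,j)$ for every $I$, as it is invariant. It is also primitive, because contraction with $\omega_I$ commutes with $Sp(n)$ and $2e_1 + \cdots + 2e_j$ is not a weight of $Sp(n)$ on $\Lambda^{2j-2} \p$. The Hodge--Riemann relations give $(-1)^j \eta_j^2 \wedge \omega_I^{2n-2j} > 0$, and on averaging over $I$ we obtain
\begin{equation}
\label{Pj}
(-1)^j \eta_j \wedge \eta_j \wedge \Omega^{n-j} > 0.
\end{equation}
Consequently, $\Omega^{(k-j)/2} \wedge P_j$ is nonzero when $j \le k$ and $j \equiv k \ (2)$. By the multiplicities above, these are the only copies of the types $P_j$ in $\Lambda^{2k} \p$.

The projection onto invariant forms commutes with the Laplacian, so we may replace $\eta$ with its harmonic part. We then have $\eta = \sum \Omega^{(k-j)/2} \wedge \eta_j$, summed over $j \equiv k \ (2)$. The cross terms in $\eta^2 \wedge \Omega^{n-k}$ vanish by Schur's lemma, and the others have the sign $(-1)^k$ by (\ref{Pj}).
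\end{proof}

\section{The tensors $Df$ and $A_\omega$}
\label{tensors}

In this section we define a notion of closedness for Hermitian tensors, under which mixed discriminants may be integrated by parts, and give the two examples we need.

\subsection{Closed tensors}

Let $v_i$ be a local basis of $E$, with dual basis $v^i$. For a section $\beta$ of $\Lambda^k E^*$, possibly with coefficients in another homogeneous bundle, and $h \in H$, we define
\[
\delta_h \beta = \sum_i v^i \wedge \nabla_{v_i \otimes h} \beta.
\]
This is tensorial in $h$, and is an antiderivation in $\beta$. We say that a Hermitian tensor $\alpha$ is \emph{closed} if $\delta_h \widehat{\alpha} = 0$ for all $h$.

If $f$ is a smooth real function, we let $\mathcal{H} f$ be the average of $\Hess f$ under $Sp(1)$, and set
\[
Df = f \cdot 1 + \tfrac{1}{2} \mathcal{H} f.
\]
Note that $D1 = 1$. If $\omega$ is a real invariant 2-form, we write $\omega = \langle S \, \cdot, \cdot \rangle$ with $S$ skew symmetric, and set
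\[
A_\omega = -S^2.
\]
Then $A_\omega \ge 0$ is Hermitian, and $|\omega|^2 = 2n \, \tau(A_\omega)$.

\subsection{Radial functions}

Let $r$ be the distance from a point of $X$, and $t = \tanh r$. The Hessian of a function $f(r)$ has eigenvalue $f''$ on $\partial_r$, eigenvalue $(t + t^{-1}) f'$ on the vectors $I \partial_r$, and eigenvalue $t^{-1} f'$ on the orthogonal complement of this quaternionic line. If $f_s = (\cosh r)^{-s}$, we have $f_s' = -st f_s$ and $f_s'' = (s(s+1)t^2 - s) f_s$. The eigenvalues of $Df_s / f_s$ are therefore $(1 - s/2)(1 - st^2/4)$ on the radial line and $1 - s/2$ on its complement. It follows that
\begin{equation}
\label{radial}
Df_2 = 0, \qquad \text{and} \qquad Df_s \ge \tfrac{2-s}{4} f_s \quad \text{for } 0 < s \le 2.
\end{equation}

\subsection{Integration by parts}

\begin{lemma}
\label{closed}
The tensor $Df$ is closed for every $f$. The tensor $A_\omega$ is closed if $d\omega = 0$.
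\end{lemma}

\begin{proof}
Let $h, h'$ be a basis of $H$ with $\varepsilon_H(h,h') = 1$. We have
\begin{equation}
\label{hess}
2 \widehat{\mathcal{H} f} = \sum_{i,j} \nabla^2 f(v_i \otimes h, v_j \otimes h') \, v^i \wedge v^j,
\end{equation}
and so
\[
2 \delta_{h''} \widehat{\mathcal{H} f} = \sum_{i,j,k} \nabla^3 f(v_k \otimes h'', v_i \otimes h, v_j \otimes h') \, v^k \wedge v^i \wedge v^j.
\]
The totally symmetric part of $\nabla^3 f$ contributes an expression that is alternating in $h, h', h''$, and this vanishes as $\dim H = 2$. By the Ricci identity, the remaining part is a contraction of $df$ with the curvature tensor. The space $\Hom_K(E^* \otimes H^*, \Lambda^3 E^* \otimes H^*)$ is one dimensional, and so there is a constant $c$ such that
\[
\delta_h \widehat{\mathcal{H} f} = c \, \delta_h f \wedge \varepsilon
\]
for all $f$ and $h$. Because $\mathcal{H} f_2 = -2 f_2 \cdot 1$ by (\ref{radial}), we must have $c = -2$. This says that $Df$ is closed.

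Next, view $S$ as an endomorphism of $E$, and let $\sigma(x,y) = \varepsilon(Sx,y)$. Then $\sigma$ is symmetric and $\omega = \sigma \otimes \varepsilon_H$. For $x, y, z \in E$ we have
\[
d\omega(x \otimes h, y \otimes h, z \otimes h') = (\nabla_{x \otimes h} \sigma)(y,z) - (\nabla_{y \otimes h} \sigma)(x,z).
\]
If $d\omega = 0$, this implies that $\delta_h S = 0$ when $S$ is considered as a section of $\Lambda^1 E^*$ with coefficients in $E$. As $\widehat{A}_\omega(x,y) = \varepsilon(Sx,Sy)$ is a parallel contraction of $S \wedge S$, we obtain $\delta_h \widehat{A}_\omega = 0$.
\end{proof}

If $f$ is a function and $\alpha_1, \ldots, \alpha_n$ are Hermitian tensors on $Y$, we define
\[
W(f; \alpha_1, \ldots, \alpha_n) = \int f \det(\alpha_1, \ldots, \alpha_n).
\]

\begin{lemma}
\label{parts}
If $\alpha_2, \ldots, \alpha_n$ are closed, then
\[
W(g; Df, \alpha_2, \ldots, \alpha_n) = W(f; Dg, \alpha_2, \ldots, \alpha_n).
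\]
In particular, $\int \tau(Df) = \int f$.
\end{lemma}

\begin{proof}
Let $\gamma = \widehat{\alpha}_2 \wedge \cdots \wedge \widehat{\alpha}_n$, so that $\delta_h \gamma = 0$. Define $Z_h \in E$ by $\iota_{Z_h} \varepsilon^n = g \, \delta_h f \wedge \gamma$. The complex vector field $Z = Z_{h'} \otimes h - Z_h \otimes h'$ is independent of the symplectic basis $h, h'$, and is defined on $Y$. We compute its divergence at a point, using a basis whose covariant derivative vanishes there. By (\ref{hess}),
\begin{align*}
(\operatorname{div} Z) \, \varepsilon^n & = \delta_h( g \, \delta_{h'} f \wedge \gamma) - \delta_{h'}( g \, \delta_h f \wedge \gamma) \\
& = \big( 4 g \, \widehat{\mathcal{H} f} + \delta_h g \wedge \delta_{h'} f + \delta_h f \wedge \delta_{h'} g \big) \wedge \gamma.
\end{align*}
Integrating shows that $W(g; \mathcal{H} f, \alpha_2, \ldots, \alpha_n)$ is symmetric in $f$ and $g$, and the same is clearly true of $W(g; f \cdot 1, \alpha_2, \ldots, \alpha_n)$.
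\end{proof}

\section{The measures $\det A$}
\label{measures}

\subsection{A Hodge index theorem}

\begin{prop}
\label{index}
Let $u > 0$ be a smooth function on $Y$ with $Du > 0$, and let $C_3, \ldots, C_n > 0$ be closed. Define
\[
Q(\alpha, \beta) = W(u; \alpha, \beta, C_3, \ldots, C_n).
\]
If $\alpha$ and $\beta$ are closed and $Q(\beta, \beta) > 0$, then $Q(\alpha, \alpha) Q(\beta, \beta) \le Q(\alpha, \beta)^2$.
\end{prop}

\begin{proof}
It suffices to show that $Q(\alpha, \alpha) \le 0$ for all closed $\alpha$ with $Q(\alpha, Du) = 0$, as $Q$ is then not positive definite on any plane of closed tensors.

Write $[\alpha, \beta] = \det(\alpha, \beta, C_3, \ldots, C_n)$. At each point we have $[Du, Du] > 0$, and by (\ref{alex}) the form $[\cdot, \cdot]$ is negative semidefinite on the orthogonal complement of $Du$. Define
\[
w = \frac{[Du, Du]}{u}, \qquad Lf = \frac{[Df, Du]}{w}, \qquad (f,g) = \int fg w.
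\]
Lemmas \ref{closed} and \ref{parts} give
\begin{equation}
\label{move}
Q(\alpha, Df) = \int f \, [\alpha, Du] \quad \text{for all closed } \alpha,
\end{equation}
and in particular $(Lf, g) = Q(Df, Dg)$. The operator $L$ is therefore symmetric. Its second order part evaluated on a covector $\xi \neq 0$ is $[P, Du]/2w$, where $P \ge 0$ is the average of $\xi \otimes \xi$ under $Sp(1)$, and this is positive by monotonicity of the mixed discriminant. Hence $L$ is elliptic, with discrete spectrum that is bounded above. Because $Lu = u$ and $u > 0$, the largest eigenvalue is $1$, and it is simple.

By (\ref{alex}), we have
\[
(Lf, Lf) = \int u \frac{[Df, Du]^2}{[Du, Du]} \ge \int u \, [Df, Df] = (Lf, f).
\]
Every eigenvalue $\lambda$ thus satisfies $\lambda^2 \ge \lambda$, and so those other than $1$ are $\le 0$. In other words,
\begin{equation}
\label{gap}
Q(Df, Df) \le 0 \quad \text{if } (f,u) = 0.
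\end{equation}

Now let $\alpha$ be closed with $Q(\alpha, Du) = 0$, and put $\phi = [\alpha, Du]/w$. We claim that $\phi$ is orthogonal to $\ker L$. If $Lg = 0$ then $[Dg, Du] = 0$, so that $[Dg, Dg] \le 0$ everywhere. As $\int u [Dg, Dg] = (Lg,g) = 0$, we have $[Dg, Dg] = 0$ everywhere. A null vector of a semidefinite form lies in its radical, so at each point $Dg$ is orthogonal both to $Du$ and to its orthogonal complement. Hence $[\alpha, Dg] = 0$, and $(\phi, g) = Q(\alpha, Dg) = 0$ by (\ref{move}).

We may therefore solve $Lf = \phi$ with $f$ smooth. We have
\[
(f, u) = (f, Lu) = (\phi, u) = Q(\alpha, Du) = 0.
\]
The closed tensor $\eta = \alpha - Df$ satisfies $[\eta, Du] = 0$ everywhere. It follows that $Q(\eta, \eta) \le 0$, and that $Q(\eta, Df) = 0$ by (\ref{move}). Combining these with (\ref{gap}) gives $Q(\alpha, \alpha) = Q(\eta, \eta) + Q(Df, Df) \le 0$.
\end{proof}

When $u = 1$ and $C_i = 1$, we have $L = 1 + \Delta/8n$, and (\ref{gap}) is Kostant's bound $\lambda_1(Y) \ge 8n$ \cite{K}. Proposition \ref{index} may be thought of as a nonlinear form of this spectral gap.

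\subsection{An Alexandrov--Fenchel inequality}

\begin{prop}
\label{mixed}
Let $v \ge 0$ be a smooth function on $Y$ with $Dv \ge 0$, and let $A \ge 0$ be closed. Then
\[
\int v \det A \le 5^{n^2} \Big( \int v \Big) \Big( \int \tau(A) \Big)^n.
\]
\end{prop}

\begin{proof}
By adding a small multiple of $1$ to $A$ and rescaling, we may assume that $A > 0$ and $\int v = \int \tau(A) = 1$. Let $u = 1 + v$, so that $u \ge 1$, $Du \ge 1$, and $\int u = 2$. We apply Proposition \ref{index} in three ways, and use the fact that a positive sequence with $z_{k-1} z_{k+1} \le z_k^2$ satisfies $z_n \le z_1^n / z_0^{n-1}$.

First, let
\[
x_k = W(u; A[k], Du[n-k]), \qquad 0 \le k \le n.
\]
Taking $\alpha = A$, $\beta = Du$, and $(C_3, \ldots, C_n) = (A[k-1], Du[n-k-1])$ gives $x_{k-1} x_{k+1} \le x_k^2$. As $x_0 \ge 1$, we obtain
\begin{equation}
\label{step1}
\int v \det A \le x_n \le x_1^n.
\end{equation}

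Second, Lemma \ref{parts} implies that $W(u_1; Du_2, \ldots, Du_n, A)$ is symmetric in the functions $u_1, \ldots, u_n$. Let $y_k$ be its value when $k$ of them are equal to $u$ and the rest to $1$, so that $y_0 = 1$ and $y_n = x_1$. Given $1 \le k \le n-1$, take $k-1$ copies of $u$ and $n-k-1$ copies of $1$. Because $n \ge 3$, this list is not empty. We use one of its members as the weight in Proposition \ref{index}, and let the $C_i$ be $A$ together with the images under $D$ of the others. Taking $\alpha = Du$ and $\beta = D1$ gives $y_{k-1} y_{k+1} \le y_k^2$, and so
\begin{equation}
\label{step2}
x_1 = y_n \le y_1^n.
\end{equation}

Third, take the weight and all $C_i$ equal to $1$, and let $\alpha = Du + A$ and $\beta = 1$. We have $Q(1,1) = 1$ and $Q(\alpha, 1) = \int \tau(\alpha) = 3$, so that
\[
2 y_1 = 2 Q(Du, A) \le Q(\alpha, \alpha) \le 9.
\]
Together with (\ref{step1}) and (\ref{step2}), this completes the proof.
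\end{proof}

\subsection{The mass of a ball}

We now choose $v$. Fix $x \in Y$ and $0 < s \le 2$. For each lift $\widetilde{x}$ of $x$ to $X$, let $f_{\widetilde{x}} = \cosh^{-s} d(\widetilde{x}, \cdot)$, and for $p > (4n+2)/s$ define
\[
v_{s,p} = \Big( \sum_{\widetilde{x}} f_{\widetilde{x}}^p \Big)^{1/p}.
\]
Every covariant derivative of $f_{\widetilde{x}}$ is bounded by a multiple of $f_{\widetilde{x}}$, so the series converges with all its derivatives, and $v = v_{s,p}$ is a smooth function on $Y$. If we set $c_{\widetilde{x}} = (f_{\widetilde{x}}/v)^p$ and $\xi_{\widetilde{x}} = d \log f_{\widetilde{x}}$, then $\sum c_{\widetilde{x}} = 1$ and
\[
\frac{\Hess v}{v} = \sum c_{\widetilde{x}} \frac{\Hess f_{\widetilde{x}}}{f_{\widetilde{x}}} + (p-1) \Big( \sum c_{\widetilde{x}} \, \xi_{\widetilde{x}}^{\otimes 2} - \Big( \sum c_{\widetilde{x}} \, \xi_{\widetilde{x}} \Big)^{\otimes 2} \Big).
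\]
The second term is positive semidefinite, and so (\ref{radial}) gives
\begin{equation}
\label{convex}
Dv_{s,p} \ge \tfrac{2-s}{4} v_{s,p}.
\end{equation}
As $p \to \infty$, $v_{s,p}$ decreases to $v_s = \cosh^{-s} d_Y(x, \cdot)$.

\begin{prop}
\label{local}
If $A \ge 0$ is closed and $x \in Y$, we have
\[
\int 1_{B(x,1)} \det A \ll V^{-1/(2n+1)} \Big( \int \tau(A) \Big)^n.
\]
\end{prop}

\begin{proof}
Apply Proposition \ref{mixed} to $v_{2,p}$ and let $p \to \infty$. As $v_2 \gg 1$ on $B(x,1)$, it remains to bound $\int v_2$. We lift $Y$ to the Dirichlet domain centered at a lift of $x$, and split the integral at distance $R$. This gives
\[
\int v_2 \ll V^{-1} e^{4nR} + e^{-2R},
\]
and choosing $e^{(4n+2)R} = 2+V$ gives $\int v_2 \ll V^{-1/(2n+1)}$.
\end{proof}

We note another consequence, which is not needed for Theorem \ref{main}. A ball that covers a fixed proportion of $Y$ must have radius at least $\log V/(4n+2) - O(1)$, and the following shows that this is always correct to within a factor of two.

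\begin{cor}
\label{balls}
Let $\epsilon > 0$. If $V$ is sufficiently large, every ball in $Y$ of radius $(1+\epsilon) \log V/(2n+2)$ has volume $\gg_\epsilon V$.
\end{cor}

\begin{proof}
Let $s < 2$. Proposition \ref{mixed} with $v = v_{s,p}$ and $A = Dv$, combined with (\ref{convex}), gives $\int v_s^{n+1} \ll_s (\int v_s)^{n+1}$. The left hand side is $\gg V^{-1} \ell^{-4n}$ by (\ref{inj}). The set on which $v_s \ge \tfrac{1}{2} \int v_s$ carries at least half of $\int v_s$, and so has measure $\gg_s 1$ by H\"older's inequality. On this set we have $s \, d_Y(x, \cdot) \le \log(V \ell^{4n})/(n+1) + O_s(1)$, and we take $s$ close to $2$.
\end{proof}

\subsection{The total mass}

\begin{prop}
\label{total}
If $\omega$ is a real harmonic 2-form on $Y$, then
\[
\int \det A_\omega \ge (2n+1)^{1-n} \Big( \int \tau(A_\omega) \Big)^n.
\]
\end{prop}

\begin{proof}
We may assume that $\omega \neq 0$. Define
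\[
m_k = \frac{(-1)^k}{V} \int_Y \omega^{2k} \wedge \Omega^{n-k}, \qquad 0 \le k \le n.
\]
Let $a_1, \ldots, a_n$ be the eigenvalues of $A_\omega = -S^2$ at a point, and let $I$ and $J$ be anticommuting complex structures there. The symmetric endomorphism $IS$ has square $A_\omega$ and anticommutes with $J$. The eigenvalues of the $(1,1)$-form $\omega$ relative to $\omega_I$ are therefore $\pm \sqrt{a_i}$. If $\sigma_k$ denotes the $k$th elementary symmetric function, it follows that
\[
\omega^{2k} \wedge \omega_I^{2n-2k} = (-1)^k (2k)! \, (2n-2k)! \, \sigma_k(a_1, \ldots, a_n) \vol.
\]
Averaging over $I$ gives $m_k = (2k)! \, (2n-2k+1)! \int \sigma_k$, and in particular
\[
m_0 = (2n+1)!, \qquad m_1 = (2n)! \int \tau(A_\omega), \qquad m_n = (2n)! \int \det A_\omega.
\]
For $2 \le k \le n$, we apply the Cauchy--Schwarz inequality for the semidefinite form of Lemma \ref{HR} to the closed invariant forms $\omega^k$ and $\omega^{k-2} \wedge \Omega$. This gives $m_{k-1}^2 \le m_k m_{k-2}$. As $m_0$ and $m_1$ are positive, we obtain $m_n \ge m_1^n / m_0^{n-1}$, which is the stated inequality.
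\end{proof}

\section{Proof of Theorem \ref{main}}
\label{proof}

\subsection{The upper bound}
\label{proofupper}

Let $b = b_2(Y)$. We give the space of real harmonic 2-forms the Euclidean norm $\| \omega \|^2 = \int \tau(A_\omega)$. If $\omega_1, \ldots, \omega_b$ is an orthonormal basis, we define
\[
B = A_{\omega_1} + \cdots + A_{\omega_b}.
\]
This is independent of the basis, because $A_\omega$ is quadratic in $\omega$. We shall compare two estimates for $\int \det B$.

Let $\omega = \sum t_i \omega_i$, where the $t_i$ are independent standard Gaussians, so that $\bE A_\omega = B$. Fix a point of $Y$ and $\kappa > 0$, and let $T = (B + \kappa \cdot 1)^{-1/2}$ at that point. As $\det$ is the fourth root of the usual determinant on positive semidefinite tensors, the inequality of arithmetic and geometric means gives
\[
\frac{\det A_\omega}{\det (B + \kappa \cdot 1)} = \det(T A_\omega T) \le \tau(T A_\omega T)^n.
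\]
Now $\tau(T A_\omega T)$ is a nonnegative quadratic form in the $t_i$ with expectation at most $1$. On diagonalising it and applying Jensen's inequality, we see that its $n$th moment is at most $\bE t_1^{2n}$. Letting $\kappa \to 0$ gives $\bE \det A_\omega \ll \det B$ everywhere. Proposition \ref{total} therefore implies that
\begin{equation}
\label{Blower}
\int \det B \gg \bE \int \det A_\omega \gg \bE \| \omega \|^{2n} \ge b^n.
\end{equation}

To bound $\int \det B$ from above, we show that on any small ball $B$ is almost a sum of a few terms $A_\omega$. Let $M = V \ell^{4n}$. By (\ref{inj}) and the local elliptic estimate, a harmonic 2-form with $\| \omega \| = 1$ satisfies $|\omega|^2 \ll M$ everywhere. At any given point, we may choose the basis so that all but $O(1)$ of the $\omega_i$ vanish there. Hence $|B| \ll M$ everywhere, and $b = \int \tau(B) \ll M$.

The Laplacian on $X$ is elliptic with analytic coefficients, so its solutions satisfy Cauchy estimates \cite{MN}, which are uniform because $X$ is homogeneous. Consequently there is $0 < r < 1$, depending only on $n$, with the following property: a harmonic 2-form on $X$ that is bounded by $1$, and vanishes to order $N$ at a point, is $O(2^{-N})$ on the ball of radius $r$ about that point.

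Let $x \in Y$. The forms vanishing to order $N$ at $x$ form a subspace of codimension $m \ll N^{4n}$. Choose the orthonormal basis so that this subspace is spanned by $\omega_{m+1}, \ldots, \omega_b$, and let
\[
B_x = A_{\omega_1} + \cdots + A_{\omega_m}.
\]
On $B(x,r)$ we have $|B - B_x| \ll 4^{-N} bM \ll 4^{-N} M^2$, and so
\[
\det B \le \det B_x + O(4^{-N} M^{n+1}).
\]
We may choose $N \ll \ell$, independently of $x$, so that the error term is at most $1$. The tensor $B_x \ge 0$ is closed by Lemma \ref{closed}, and $\int \tau(B_x) = m \ll \ell^{4n}$. Proposition \ref{local} then gives
\[
\int 1_{B(x,r)} \det B_x \ll V^{-1/(2n+1)} \ell^{4n^2}.
\]

By (\ref{inj}), $Y$ may be covered by $O(V \ell^{4n})$ balls of radius $r$. Partitioning $Y$ into subsets of these balls and summing, we obtain
\[
\int \det B \ll 1 + V^{2n/(2n+1)} \ell^{4n^2 + 4n}.
\]
Comparing this with (\ref{Blower}) and taking $n$th roots gives $b \ll V^{2/(2n+1)} \ell^{4n+4}$, which proves Theorem \ref{main}.

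\subsection{The lower bound}
\label{prooflower}

We finish by recalling the standard argument which shows that the exponent cannot be lowered below $1/(n+3)$. In this section, implied constants may depend on the tower.

By a theorem of Li \cite{Li}, there is a cocompact congruence lattice $\Gamma$ in $Sp(n,1)$ with $H^2(\Gamma, \C) \neq 0$, and we may assume it is torsion free. Let $G/F$ be the simply connected group defining $\Gamma$, and let $\Pi$ be an automorphic representation of $G$ that contributes to $H^2(\Gamma, \C)$. Choose a finite place $w$ of odd residue cardinality $q$, prime to the level, at which $G(F_w) \simeq Sp_{2n+2}(F_w)$. Let $K_k \subset G(F_w)$ and $\Gamma_k \subset \Gamma$ be the principal congruence subgroups of level $w^k$, and let $Y_k = \Gamma_k \backslash X$. We have
\[
b_2(Y_k) \ge \dim \Pi_w^{K_k}, \qquad \vol(Y_k) \ll q^{k(n+1)(2n+3)}.
\]

By strong approximation, $\Pi_w$ is infinite dimensional. The maximal nilpotent orbits in its local character expansion have positive coefficients \cite{MW}, so that $\dim \Pi_w^{K_k} \gg q^{kd/2}$, where $d > 0$ is the largest of their dimensions. These orbits are also special \cite{Mo}. The only nonzero nilpotent orbit of $\mathfrak{sp}_{2n+2}$ of dimension less than $4n+2$ is the minimal orbit, which is not special, and hence $d \ge 4n+2$. It follows that
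\[
b_2(Y_k) \gg \vol(Y_k)^{\theta}, \qquad \text{where} \quad \theta = \frac{2n+1}{(n+1)(2n+3)} > \frac{1}{n+3}.
\]

\end{document}
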